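\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\T}{{\mathcal T}}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mg}{mag}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\SL}{SL}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\title[Growth of quotients without negative curvature]{Growth of quotients of groups acting by isometries on geodesic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an acylindrically hyperbolic group, an infinite finitely generated linear group in which no two infinite normal subgroups commute, or a Baumslag--Solitar group $\BS(k,l)$ with $2\le |k|<|l|$. We prove that every proper cocompact action of $G$ on a proper geodesic space, and more generally every statistically convex-cocompact one, is growth tight. In particular, finitely generated Zariski dense subgroups of simple algebraic groups are growth tight for all word metrics, and the minimal growth rate of $\BS(2,3)$ is not attained. We also prove that, for non-elementary proper actions with a hyperbolic isometry on Gromov hyperbolic spaces, growth tightness is equivalent to statistical convex-cocompactness. These results extend theorems of Sabourau, Arzhantseva--Cashen--Tao and Ding--Yang.
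\end{abstract}

\maketitle

\section{Introduction}

This article is about the loss of exponential growth that occurs when relations are added to a group. Throughout, $G$ is a group acting properly by isometries on a proper geodesic metric space $X=(X,|\cdot|)$ with origin $O$. We set $\|g\|=|O\,gO|$ and $d(g,h)=\|g^{-1}h\|$, and we write $B(r)$ for the finite set $\{g\in G\mid \|g\|\le r\}$. The exponential growth rates of a subset $A\subset G$ and of the quotient of $G$ by a subgroup $H$ are
\begin{align*}
\omega(A)&=\limsup_{r\to\infty}\tfrac1r\log\card (A\cap B(r)),\\
\omega(H\backslash G)&=\limsup_{r\to\infty}\tfrac1r\log\card\{Hg\mid g\in B(r)\}.
\end{align*}
The action is \emph{growth tight} if $\omega(G/N)<\omega(G)$ for every infinite normal subgroup $N$. Word metrics correspond to the case where $X$ is a Cayley graph.

\medskip

The notion is due to R.~Grigorchuk and P.~de~la~Harpe \cite{grh}. Growth tightness was established by G.~Arzhantseva and I.~Lysenok \cite{al} for word metrics on hyperbolic groups, and by A.~Sambusetti \cite{sam02,sam08} for free products and for closed negatively curved manifolds. S.~Sabourau then obtained the following statement, where \emph{non-elementary} means not virtually cyclic.

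\begin{theorem}[\cite{sab}]\label{theo:sab}
If $G$ is non-elementary, $X$ is Gromov hyperbolic and the action is cocompact, then the action is growth tight.
\end{theorem}

To describe later progress, we need some vocabulary.

\begin{definition}\label{def:scc}
For $R>0$, let $G_R$ be the set of $g\in G$ such that the closed $R$-balls around $O$ and $gO$ are joined by a geodesic segment, possibly reduced to a point, all of whose interior points are at distance greater than $R$ from the orbit $GO$. The action is \emph{statistically convex-cocompact} if $\omega(G_R)<\omega(G)$ for some $R>0$. (The condition comes from \cite{act} and the name from \cite{y19}.)

A subset $Y\subset X$ is \emph{$C$-contracting} if the nearest point projection to $Y$ of every geodesic segment at distance at least $C$ from $Y$ has diameter at most $C$. An element $h\in G$ is \emph{strongly contracting} if $n\mapsto h^nO$ is a quasi-isometric embedding whose image is $C$-contracting for some $C$.

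A group is \emph{acylindrically hyperbolic} if it has an acylindrical action with two independent hyperbolic isometries on some geodesic Gromov hyperbolic space \cite{osin}. It is \emph{linear} if it embeds in ${\rm GL}_n$ over some field, of any characteristic.
\end{definition}

If the action is cocompact, then $G_R$ is finite for large $R$. Hence cocompact actions of groups of exponential growth are statistically convex-cocompact.

W.~Yang \cite{y14} replaced hyperbolicity in Theorem~\ref{theo:sab} by the existence of a strongly contracting element; see also \cite{dpps,ct,dmz} for other developments. The most general results known to us are the following two, due to G.~Arzhantseva, C.~Cashen and J.~Tao and, very recently, to L.~Ding and W.~Yang.

\begin{theorem}\label{theo:known}
The action is growth tight in each of the following cases.
\begin{enumerate}
\item {\rm(\cite{act}, see also \cite{y19})} $G$ is non-elementary and has a strongly contracting element, and the action is statistically convex-cocompact.
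\item {\rm(\cite{dy26})} $G$ is finitely generated and acylindrically hyperbolic, and $X$ is its Cayley graph for any finite generating set.
\end{enumerate}
\end{theorem}

It is noted in \cite{dy26} that the proof of (2) also applies to other cocompact actions. In (1) too, the group is acylindrically hyperbolic \cite{bbf,osin}. Our main theorem contains both statements and goes beyond this class of groups.

\begin{theorem}\label{theo:main}
Suppose that $G$ is one of the following:
\begin{enumerate}
\item[(i)] an acylindrically hyperbolic group;
\item[(ii)] an infinite finitely generated linear group in which no two infinite normal subgroups, distinct or not, commute;
\item[(iii)] a group $\BS(k,l)=\langle a,t\mid ta^kt^{-1}=a^l\rangle$ with $2\le|k|<|l|$.
\end{enumerate}
Then every statistically convex-cocompact action of $G$ is growth tight. This includes every proper cocompact action, and so every word metric given by a finite generating set.
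\end{theorem}

No curvature or contraction assumption is made on $X$. The condition on normal subgroups in (ii) cannot be dropped, since a product of two non-abelian free groups is not growth tight for its standard generators \cite{grh}. Here are two consequences.

\begin{corollary}\label{coro:lin}
Every finitely generated Zariski dense subgroup of a connected almost simple algebraic group is growth tight for all its finite generating sets.
\end{corollary}

For instance, this applies to $\SL_n(\Z[x])$ with $n\ge3$. This group has many quotients of exponential growth and is not acylindrically hyperbolic \cite{mim}.

\begin{corollary}\label{coro:bs}
No finite generating set of $\BS(2,3)$ realizes the infimum of the exponential growth rates of this group over all its finite generating sets.
\end{corollary}

The first groups with this property were non-Hopfian free products \cite{sam02}.

In the setting of Theorem~\ref{theo:sab}, we can say exactly how far cocompactness may be relaxed.

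\begin{theorem}\label{theo:iff}
Suppose that $G$ is non-elementary and has a strongly contracting element, for example a hyperbolic isometry when $X$ is Gromov hyperbolic. Then the action is growth tight if and only if it is statistically convex-cocompact.
\end{theorem}

The new implication is ``only if''. Failure of growth tightness had been observed in the presence of a parabolic subgroup of full growth rate, see \cite{dpps} and the remark after \cite[Theorem~1.2]{hly}.

Finally, normality can often be weakened. Given a finite set $\Phi\subset G$, a subgroup is \emph{$\Phi$-confined} if all its conjugates meet $\Phi$. The groups in the next statement have a maximal finite normal subgroup, denoted by $K(G)$.

\begin{theorem}\label{theo:conf}
Let $G$ be acylindrically hyperbolic or as in Corollary~\ref{coro:lin}, and let the action be statistically convex-cocompact. For every finite set $\Phi\subset G\setminus K(G)$, there is $\omega_0<\omega(G)$ such that $\omega(H\backslash G)\le\omega_0$ for all $\Phi$-confined subgroups $H$.
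\end{theorem}

In the two situations of Theorem~\ref{theo:known}, this is due to Ding and Yang \cite{dy24,dy26}.

\medskip

As in \cite{sam02,sab}, we create new elements of $G$ by inserting elements of $N$. As in \cite{dy24,dy26}, the insertions take place at linearly many places along a geodesic. The difference is that we never try to recover these places from the resulting element, which is where negative curvature was used. We rely on a product set estimate instead, as explained in the next section.

\begin{notation}
For $F,P\subset G$, we write $F^P=\{pfp^{-1}\mid p\in P,\ f\in F\}$.
\end{notation}

\section{Outline of the proof}

We borrow the following quantity from additive combinatorics, cf.~\cite{pet}.

\begin{definition}
The \emph{magnification} of a finite set $A\subset G$ is
\[
\mg(A)=\inf_T\frac{\card (AT)}{\card T},
\]
where $T$ runs over the nonempty finite subsets of $G$. The magnification of an infinite set is the supremum of the magnifications of its finite subsets.
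\end{definition}

Magnification is nondecreasing in $A$ and invariant under conjugation. If $A$ lies in a subgroup, it can be computed in that subgroup, as one sees by splitting $T$ along right cosets. By induction, finite sets satisfy
\begin{equation}\label{eq:prod}
\card(A_1\cdots A_k)\ge\mg(A_1)\cdots\mg(A_k).
\end{equation}

\begin{definition}
A \emph{track} is a sequence $(q_j)_{j\ge0}$ in $G$ such that
\[
d(q_i,q_j)\ge|i-j|\ \text{ for all } i,j,\quad\text{and}\quad
\liminf_{j\to\infty}\frac1j\sum_{i<j}d(q_i,q_{i+1})<\infty.
\]
A finite set $F\subset G$ is \emph{dispersive} if $\mg(F^P)=\infty$ whenever $P$ is the set of terms of a track.
\end{definition}

This is reminiscent of Powers' averaging over conjugates \cite{pow}, except that the conjugating elements are imposed and cannot be chosen. The following criterion holds for every group.

\begin{proposition}\label{prop:crit}
Suppose that the action is statistically convex-cocompact, and let $F_1,\dots,F_s$ be dispersive sets. There is $\omega_0<\omega(G)$ such that $\omega(H\backslash G)\le\omega_0$ for every subgroup $H$ each of whose conjugates contains one of the $F_i$.
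\end{proposition}

The idea is as follows. For most $g$, a geodesic from $O$ to $gO$ passes near linearly many orbit points $pO$ (Section~\ref{sec:itin}). We group these points into long blocks and make one insertion in each block. Each insertion adds a bounded amount to the norm, whatever the length of the blocks. By \eqref{eq:prod}, it multiplies the number of elements of $Hg$ obtained by a factor which is as large as we wish (Section~\ref{sec:insert}).

It then remains to find dispersive sets. In case (i), we use projections to axes and Ramsey's theorem (Sections~\ref{sec:class} and~\ref{sec:ah}). In cases (ii) and (iii), we show that finite magnification produces a measure whose translates are all dominated by a single finite measure, and we rule out such measures on projective spaces and on boundaries of trees (Sections~\ref{sec:meas} to~\ref{sec:bs}). The converse in Theorem~\ref{theo:iff} is proved in Section~\ref{sec:conv}.

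\section{Traveling along the orbit}\label{sec:itin}

Our aim here is to show that few geodesics spend little time near the orbit. The count is of the same kind as those in \cite{y19}.

Suppose that $\omega(G_R)<\omega(G)$, and fix a real number $\sigma$ strictly between them. Since $e\in G_R$, we have $\sigma>0$. The set $U=B(4R+1)\,G_R$ has the same growth rate as $G_R$, so
\[
Q=\sum_{u\in U}e^{\sigma(2R-\|u\|)}\in(1,\infty).
\]

For each $g\in G$, choose a geodesic $c:[0,\|g\|]\to X$ from $O$ to $gO$. Let $\Lambda$ be the closed set of times $t$ such that $\dist(c(t),GO)\le R$. Put $t_0=0$ and, as long as possible,
\[
t_{i+1}=\min\{t\in\Lambda\mid t\ge t_i+2R+1\}.
\]
The process stops at an index $m=m(g)\le\|g\|/(2R+1)$. Choose $p_i\in G$ with $|p_iO\,c(t_i)|\le R$ and $p_0=e$. We call $(p_0,\dots,p_m)$ the \emph{itinerary} of $g$. With $t_{m+1}=\|g\|$ and $p_{m+1}=g$, we have
\begin{equation}\label{eq:pij}
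t_j-t_i-2R\le d(p_i,p_j)\le t_j-t_i+2R\qquad(0\le i\le j\le m+1).
\end{equation}
It follows that
\begin{equation}\label{eq:itin}
d(p_i,p_j)\ge|i-j|\ \text{ for } i,j\le m,\quad\text{and}\quad\sum_{i<m}d(p_i,p_{i+1})\le2\|g\|.
\end{equation}

\begin{lemma}\label{lem:few}
For all $\theta,n>0$, the number of $g\in B(n)$ with $m(g)\le\theta n$ is at most $(\theta n+1)\,Q^{\theta n+1}e^{\sigma n}$. In particular, $\omega(G)$ is finite.
\end{lemma}

\begin{proof}
We first check that $u_i=p_i^{-1}p_{i+1}$ lies in $U$ for $0\le i\le m$. If $t_{i+1}\le t_i+2R+1$, which is the case for $i=m$, then $\|u_i\|\le4R+1$. Otherwise, let $t$ be the largest element of $\Lambda\cap[t_i,t_i+2R+1]$, and choose $q\in G$ with $|qO\,c(t)|\le R$. Then $\|p_i^{-1}q\|\le4R+1$. The interval $(t,t_{i+1})$ is disjoint from $\Lambda$, so $q^{-1}p_{i+1}\in G_R$.

Now $g=u_0\cdots u_m$, and $\sum_i(\|u_i\|-2R)\le\|g\|$ by \eqref{eq:pij}. Hence, for each $m$,
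\[
\sum_{m(g)=m}e^{-\sigma\|g\|}\le Q^{m+1}.
\]
Thus at most $Q^{m+1}e^{\sigma n}$ elements of $B(n)$ satisfy $m(g)=m$, and we sum over $m\le\theta n$. For $\theta=1$, the whole of $B(n)$ is counted.
\end{proof}

\section{Inserting dispersive sets}\label{sec:insert}

This section contains the proof of Proposition~\ref{prop:crit}. We keep the previous notations and set
\begin{equation}\label{eq:const}
\theta=\frac{\omega(G)-\sigma}{2\log Q},\quad \tau=\frac4\theta,\quad
\lambda=2R+\max_{f\in\bigcup F_i}\|f\|,\quad \kappa=e^{\lambda\omega(G)+1}.
\end{equation}
A finite or infinite sequence $(q_0,q_1,\dots)$ is \emph{regular} if $d(q_i,q_j)\ge|i-j|$ for all $i,j$, and $\sum_{i<j}d(q_i,q_{i+1})\le\tau j$ for all $j$.

\begin{lemma}\label{lem:M}
There is an integer $M\ge1$ such that, for every regular sequence $(q_0,\dots,q_{M-1})$ and all labels $\ell_0,\dots,\ell_{M-1}\in\{1,\dots,s\}$,
\[
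\mg\Big(\bigcup_{j<M}q_jF_{\ell_j}q_j^{-1}\Big)\ge\kappa.
\]
\end{lemma}

\begin{proof}
Suppose that there are counterexamples of every length. After a left translation, they satisfy $q_0=e$, and so $\|q_j\|\le\tau j$. There are finitely many such counterexamples of each length, and an initial segment of a counterexample is again one. K\"onig's lemma yields an infinite labeled regular sequence with $\mg(\bigcup_jq_jF_{\ell_j}q_j^{-1})\le\kappa$.

Some label $\ell$ occurs along a set of indices $n_0<n_1<\cdots$ of upper density at least $1/s$, so that $\liminf n_j/j\le s$. As $\sum_{i<j}d(q_{n_i},q_{n_{i+1}})\le\tau n_j$, the sequence $(q_{n_j})$ is a track. This contradicts the fact that $F_\ell$ is dispersive.
\end{proof}

\begin{lemma}\label{lem:insert}
Let $H$ be as in Proposition~\ref{prop:crit}, let $g\in B(n)$ with $m(g)>\theta n$, and let $k=\lfloor\theta n/(2M)\rfloor$. Then
\[
\card\big(Hg\cap B(n+k\lambda+2R)\big)\ge\kappa^k.
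\]
\end{lemma}

\begin{proof}
Let $(p_0,\dots,p_m)$ be the itinerary of $g$. Starting from $i=0$, we repeat the following step as long as $i+M\le m$.
\begin{itemize}
\item If $(p_i,\dots,p_{i+M-1})$ is regular, we record the block $\{i,\dots,i+M-1\}$ and replace $i$ with $i+M$.
\item If not, by \eqref{eq:itin} there is $1\le j<M$ with $\sum_{i\le r<i+j}d(p_r,p_{r+1})>\tau j$, and we replace $i$ with $i+j$.
\end{itemize}
By \eqref{eq:itin} again, the steps of the second kind increase $i$ by at most $2n/\tau=\theta n/2$ in total. At the end, $i>\theta n-M$. So more than $\theta n/(2M)-1$ blocks have been recorded, hence at least $k$. Let $I_1<\dots<I_k$ be the first $k$ blocks.

For each $i$, choose $\ell_i$ with $F_{\ell_i}\subset p_i^{-1}Hp_i$. The sets
\[
A_j=\bigcup_{i\in I_j}p_iF_{\ell_i}p_i^{-1}
\]
lie in $H$ and have magnification at least $\kappa$ by Lemma~\ref{lem:M}. From \eqref{eq:prod}, the subset $A_1\cdots A_k\,g$ of $Hg$ has at least $\kappa^k$ elements. Each of them has the form
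\[
p_{i_1}\,f_1\,(p_{i_1}^{-1}p_{i_2})\,f_2\cdots f_k\,(p_{i_k}^{-1}g)
\]
with $i_1<\dots<i_k$ and $f_j\in\bigcup F_i$. By \eqref{eq:pij}, its norm is at most $\|g\|+2R(k+1)+\sum_j\|f_j\|\le n+k\lambda+2R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
Distinct cosets are disjoint. By Lemmas~\ref{lem:few} and~\ref{lem:insert}, the number of cosets $Hg$ with $g\in B(n)$ is therefore at most
\[
(\theta n+1)\,Q^{\theta n+1}e^{\sigma n}+\kappa^{-k}\card B(n+k\lambda+2R),
\]
where $k=\lfloor\theta n/(2M)\rfloor$. With the constants \eqref{eq:const}, this gives
\begin{equation}\label{eq:gap}
\omega(H\backslash G)\le\max\Big\{\frac{\sigma+\omega(G)}2,\ \omega(G)-\frac{\theta}{2M}\Big\}.
\end{equation}
The right-hand side is less than $\omega(G)$ and does not depend on $H$.
\end{proof}

\section{Classical results about projections to axes}\label{sec:class}

We collect here the facts from negative curvature needed in Sections~\ref{sec:ah} and~\ref{sec:conv}. Let $G$ act by isometries on a geodesic space $Z$ with basepoint $z$, and let $h\in G$. We consider two situations:
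\begin{enumerate}
\item[(A)] $Z$ is Gromov hyperbolic, the action is acylindrical and $h$ is a hyperbolic isometry;
\item[(B)] $(Z,z)=(X,O)$ and $h$ is strongly contracting.
\end{enumerate}
Let $E=E(h)$ be the group of all $g$ such that $g\langle h\rangle z$ is at finite Hausdorff distance from $\langle h\rangle z$. The \emph{axis} of a coset $c=pE$ is $Y_c=pEz$. We denote by $\pi_c$ the set-valued nearest point projection to $Y_c$, and we put $d_c(V,W)=\diam(\pi_c(V)\cup\pi_c(W))$ for points or subsets $V,W$ of $Z$.

\begin{lemma}[see \cite{bbf}; {\cite[\S4.5, \S6.1]{dgo}} for (A); {\cite[\S2.1, Lemma~4.1]{hly}} for (B)]\label{lem:proj}
The subgroup $\langle h\rangle$ has finite index in $E$. There is $\xi>0$ such that
\begin{enumerate}
\item $\diam\pi_c(Y_{c'})\le\xi$ for $c\ne c'$;
\item $\min\{d_c(Y_{c'},Y_{c''}),d_{c'}(Y_c,Y_{c''})\}\le\xi$ for distinct $c,c',c''$;
\item given $c',c''$, only finitely many $c$ satisfy $d_c(Y_{c'},Y_{c''})>\xi$.
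\end{enumerate}
In situation {\rm(B)}, the axes are all $C$-contracting for some $C>0$.
\end{lemma}

For $c\ne c'$ and $g\in G$, we deduce that
\begin{equation}\label{eq:behr}
\min\{d_c(gz,Y_{c'}),d_{c'}(gz,Y_c)\}\le\xi.
\end{equation}
Indeed, use (1) if $gE\in\{c,c'\}$, and (2) with $c''=gE$ otherwise.

We say that a power $h^n$, with $n\ge1$, is \emph{$L$-large} if $\langle h^n\rangle$ is normal in $E$ and each of its nontrivial elements moves every point of $Y_E$ by more than $L$. Such powers exist for every $L$. Indeed, $\langle h^n\rangle$ is normal in $E$ for sufficiently divisible $n$, and then $h^{nj}$ moves every point of $Y_E$ by exactly $|z\,h^{nj}z|$.

\begin{lemma}[{\cite[Lemma~2.1(1)]{cm}}, after \cite{cmm}]\label{lem:spin}
There is $L_0$ with the following property. Let $L\ge L_0$, and let $N$ be the normal closure in $G$ of an $L$-large power $h^n$. For every $g\in N\setminus\langle h^n\rangle$, there is a coset $c\notin\{E,gE\}$ such that $d_c(Y_E,Y_{gE})>L/2$.
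\end{lemma}

In the language of \cite{cm}, Lemma~\ref{lem:proj} makes $G/E$ the vertex set of a projection complex, and the groups $p\langle h^n\rangle p^{-1}$ form an equivariant $L$-spinning family. One takes for $c$ any pivot point of $g$ with respect to the base vertex $E$.

\begin{lemma}[{\cite[Theorem~1.1]{osin}, \cite[\S6.2]{dgo}}]\label{lem:osin}
Let $G$ act acylindrically on a geodesic Gromov hyperbolic space, with two independent hyperbolic isometries.
\begin{enumerate}
\item Every subgroup with infinite limit set contains two independent hyperbolic isometries.
\item $G$ has a maximal finite normal subgroup $K(G)$, and $E(h)=\langle h\rangle K(G)$ for some hyperbolic isometry $h$.
\end{enumerate}
\end{lemma}

\section{Dispersive sets in acylindrically hyperbolic groups}\label{sec:ah}

In this section, $G$ acts on a space $Z$ as in Lemma~\ref{lem:osin}. This action need not be related to the one on $X$.

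\begin{lemma}\label{lem:ramsey}
Let $h$ be a hyperbolic isometry, $h^n$ a $4\xi$-large power, and $F=\{e,h^n,h^{2n}\}$. If $P\subset G$ meets infinitely many left cosets of $E(h)$, then $\mg(F^P)=\infty$.
\end{lemma}

\begin{proof}
Take $p_1,p_2,\ldots\in P$ lying in distinct cosets $c_1,c_2,\dots$, and choose $y_{ij}\in\pi_{c_i}(Y_{c_j})$ for $i\ne j$. Color each triple $i<j<k$ according to whether $|y_{ij}y_{ik}|\le2\xi$ and whether $|y_{ki}y_{kj}|\le2\xi$. By Ramsey's theorem, we can pass to a subsequence on which the color is constant. Then, for every $i$, each of the two families $(y_{ij})_{j<i}$ and $(y_{ij})_{j>i}$ either has diameter at most $2\xi$, or has all its terms more than $2\xi$ apart.

Say that $i$ is \emph{exposed} for $g\in G$ if at most two indices $j\ne i$ satisfy $d_{c_i}(gz,Y_{c_j})\le\xi$.

\medskip
\noindent{\bf Fact 1.} \emph{At most five indices are exposed for a given $g$.}

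Among six exposed indices, at most $12$ ordered pairs $(i,j)$ would satisfy $d_{c_i}(gz,Y_{c_j})\le\xi$. By \eqref{eq:behr}, at least $15$ do.

\medskip
\noindent{\bf Fact 2.} \emph{For all $i$ and $g$, there is $a_{i,g}\in p_iFp_i^{-1}$ such that $i$ is exposed for $a_{i,g}\,g$.}

Let $y\in\pi_{c_i}(gz)$. Each of the three elements $a\in p_iFp_i^{-1}$ preserves $Y_{c_i}$, so $ay\in\pi_{c_i}(agz)$. If $i$ is not exposed for $ag$, then $|ay\,y_{ij}|\le\xi$ for three indices $j$. Two of these points $y_{ij}$ belong to the same family, which must then have diameter at most $2\xi$. If this happened for all three elements, two of them, say $a$ and $a'$, would lead to the same family. We would get $|ay\,a'y|\le4\xi$, contrary to the choice of $n$.

\medskip
Let $T\subset G$ be finite and $r\ge1$. The map $(i,g)\mapsto a_{i,g}\,g$ sends $\{1,\dots,r\}\times T$ to $F^{\{p_1,\dots,p_r\}}T$. Given its value, there are at most five choices for $i$ and then three for $a_{i,g}$, and these determine $g$. Thus $\mg(F^P)\ge r/15$ for every $r$.
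\end{proof}

\begin{proposition}\label{prop:ah}
Let $\Phi\subset G\setminus K(G)$ be finite. Every $\Phi$-confined subgroup $H$ contains a dispersive set.
\end{proposition}

\begin{proof}
We first show that $H$ has infinite limit set in $\partial Z$; compare \cite{cgyz}. Take $h$ as in Lemma~\ref{lem:osin}.(2). The group $E(h)$ has infinitely many conjugates. Any two of them meet in a finite subgroup, hence in $K(G)$. After conjugating $h$, we can thus assume that $E=E(h)$ is disjoint from $\Phi$.

For some $f\in\Phi$, the element $a_n=h^nfh^{-n}$ lies in $H$ for infinitely many $n>0$. As $fE\neq E$, Lemma~\ref{lem:proj}.(1) shows that $\pi_E(fh^{-n}z)$ stays in a bounded set. Hence $\pi_E(a_nz)$ is at bounded distance from $h^nz$. Since $Y_E$ is quasi-convex, $a_nz$ tends to the attracting point $h^+$ of $h$. The same argument applies to every conjugate of $H$, so the limit set of $H$ contains the infinite set $Gh^+$.

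By Lemma~\ref{lem:osin}.(1), $H$ contains independent hyperbolic isometries $h_1,h_2$. The group $E(h_1)\cap E(h_2)$ is finite, so every infinite subset of $G$ meets infinitely many left cosets of $E(h_1)$ or of $E(h_2)$. The union of the two sets given by Lemma~\ref{lem:ramsey} for $h_1$ and $h_2$ is therefore dispersive.
\end{proof}

\section{Dominated measures}\label{sec:meas}

The next lemma replaces the projections to axes in the two remaining cases.

\begin{lemma}\label{lem:meas}
Let a countable group act by homeomorphisms on a nonempty compact metric space $\Omega$, and let $A$ be a subset of finite magnification. There are a probability measure $\nu$ and a finite measure $\eta$ on $\Omega$ such that $a_*\nu\le\eta$ for all $a\in A$. Consequently:
\begin{enumerate}
\item if $0\ne\nu'\le\nu$, there is no infinite family of mutually singular measures among the $a_*\nu'$ with $a\in A$;
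\item there is no pair consisting of a closed set $C\subset\Omega$ and a sequence $(a_i)$ in $A$ such that $\nu(a_i^{-1}C)=0$ for all $i$ and $\dist(a_ix,C)\to0$ for $\nu$-almost every $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A$ as an increasing union of finite sets $A_n$. Choose nonempty finite sets $T_n$ with $\card(A_nT_n)\le(\mg(A)+1)\card T_n$. Fix $x\in\Omega$ and put
\[
\nu_n=\frac1{\card T_n}\sum_{g\in T_n}\delta_{gx},\qquad
\eta_n=\frac1{\card T_n}\sum_{g\in A_nT_n}\delta_{gx}.
\]
The masses of the $\eta_n$ are bounded, and $a_*\nu_n\le\eta_n$ for $a\in A_n$. We take for $(\nu,\eta)$ a weak-$*$ accumulation point of $(\nu_n,\eta_n)$.

The sum of mutually singular measures dominated by $\eta$ is dominated by $\eta$, which gives (1). In the situation of (2), every open neighborhood $V$ of $C$ would satisfy $\eta(V\setminus C)\ge\nu(a_i^{-1}V)\to1$. Since $\eta$ is finite, this fails when $V$ decreases to $C$.
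\end{proof}

\section{Dispersive sets in linear groups}\label{sec:lin}

We now apply Lemma~\ref{lem:meas} to projective spaces, in the spirit of Furstenberg's proof of the Borel density theorem \cite{fur}. The ground field is supplied by a lemma of E.~Breuillard and T.~Gelander.

\begin{lemma}[{\cite[Lemma~2.1]{bg}}]\label{lem:bg}
For every infinite subset $I$ of a finitely generated integral domain $\mathcal R$, there is an embedding of $\mathcal R$ into a local field under which $I$ is unbounded.
\end{lemma}

By a \emph{simple algebraic group}, we mean a connected simple group of adjoint type over an algebraically closed field. We identify it with its group of points, which is simple as an abstract group.

\begin{proposition}\label{prop:simple}
Let $\rho:G_0\to\mathbf S$ be a homomorphism from a finitely generated group to a simple algebraic group. Let $H$ be a subgroup of $G_0$ such that $\rho(H)$ is Zariski dense. There is a finite set $F\subset H$ such that $\mg(F^P)=\infty$ for every $P\subset G_0$ with $\rho(P)$ infinite.
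\end{proposition}

\begin{proof}
Using a nontrivial irreducible rational representation, we regard $\mathbf S$ as an irreducible subgroup of $\SL_n$. The entries of $\rho(G_0)$ generate a finitely generated integral domain $\mathcal R$. For $g\in G_0$, let $v(g)$ be the vector of all monomials of degree at most $n$ in the entries of $\rho(g)$. Choose a finite set $F\subset H$ such that $v(F)$ and $v(H)$ have the same span over the fraction field of $\mathcal R$. For every field $\Bbbk$ containing $\mathcal R$, the following hold.
\begin{enumerate}
\item[(a)] A polynomial of degree at most $n$ on $M_n(\Bbbk)$ which vanishes on $\rho(F)$ vanishes on $\rho(H)$.
\item[(b)] A nontrivial subgroup of $\rho(G_0)$ normalized by $\rho(H)$ spans $M_n(\Bbbk)$.
\end{enumerate}
Point (a) comes from the choice of $F$. In (b), the Zariski closure of the subgroup is normal in $\mathbf S$, so it equals $\mathbf S$. By Burnside's theorem, the subgroup contains $n^2$ linearly independent matrices. This means that some determinant is nonzero in $\mathcal R$, and so in $\Bbbk$. Note that (a) and (b) together imply that $\rho(F)$ spans $M_n(\Bbbk)$.

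Suppose that $\rho(P)$ is infinite and that $A=F^P$ has finite magnification. By Lemma~\ref{lem:bg}, we can embed $\mathcal R$ into a local field $\Bbbk$ so that $\rho(P)$ is unbounded. Let $\nu$ be the measure given by Lemma~\ref{lem:meas} for the action of $G_0$ on $\PP(\Bbbk^n)$. From now on, we write $g$ for the matrix $\rho(g)$.

\medskip
\noindent{\bf Fact.} \emph{Every proper projective subspace is $\nu$-null.}

Let $W$ be a linear subspace of least dimension $r$ with $\nu(\PP W)>0$, and suppose that $r<n$. Let $\nu'$ be the restriction of $\nu$ to $\PP W$. By minimality of $r$, the measures $a_*\nu'$ and $a'_*\nu'$ are mutually singular when $aW\ne a'W$. By Lemma~\ref{lem:meas}.(1), the set $\{aW\mid a\in A\}$ is finite. So there are distinct matrices $p_1,p_2\in\rho(P)$ with $p_1fp_1^{-1}W=p_2fp_2^{-1}W$ for all $f\in F$. Setting $q=p_2^{-1}p_1$ and $W_i=p_i^{-1}W$, this reads
\begin{equation}\label{eq:W}
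qfW_1=fW_2.
\end{equation}
Let $w_1,\dots,w_r$ be a basis of $W_2$. For an invertible matrix $f$, the relation \eqref{eq:W} means that $qfw\wedge fw_1\wedge\dots\wedge fw_r=0$ for all $w\in W_1$. These equations have degree $r+1\le n$ in $f$. By (a), \eqref{eq:W} holds for all $f\in H$.

In particular $qW_1=W_2$, so all the commutators $[q,f]=q^{-1}f^{-1}qf$ with $f\in H$ preserve $W_1$. The group they generate is normalized by $\rho(H)$, because $[q,ff']=[q,f']\,f'^{-1}[q,f]f'$. It is nontrivial, because $q\ne1$ and $\rho(H)$ has trivial centralizer in $\mathbf S$. This contradicts (b) and proves the Fact.

\medskip
Take a sequence $(p_i)$ in $\rho(P)$ tending to infinity. Divide each of $p_i$ and $p_i^{-1}$ by one of its entries of largest absolute value. Along a subsequence, the resulting matrices converge to nonzero matrices $u$ and $u'$. As $\det p_i=1$, the matrix $u$ is singular. Since $\rho(F)$ spans $M_n(\Bbbk)$, there is $f\in F$ with $ufu'\ne0$.

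For every $x\notin\PP(\ker ufu')$, the points $p_ifp_i^{-1}x$ converge to a point of the proper subspace $C=\PP(\operatorname{im}u)$. By the Fact, $\PP(\ker ufu')$ and all the translates of $C$ are $\nu$-null. This contradicts Lemma~\ref{lem:meas}.(2).
\end{proof}

\begin{proposition}\label{prop:lin}
Let $G$ be as in Theorem~\ref{theo:main}.{\rm(ii)}. Then every infinite normal subgroup $N$ is non-solvable and contains a dispersive set.
\end{proposition}

\begin{proof}
Embed $G$ in a general linear group over an algebraically closed field. For a subgroup $A\subset G$, let $A^\circ$ be its intersection with the identity component of its Zariski closure. Then $A^\circ$ has finite index in $A$, has irreducible closure, and is normal in $G$ if $A$ is.

If $A$ and $A'$ are infinite normal subgroups of $G$, then $[A,A']$ is infinite. Otherwise, the commutator map would take finitely many values on the dense subset $A^\circ\times A'^\circ$ of an irreducible variety. It would be constant there, and $A^\circ$ and $A'^\circ$ would commute. Applying this along the derived series, we see that solvable normal subgroups of $G$ are finite.

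Let $G_0=G^\circ$, with Zariski closure $\mathbf G$, and let $N_0=N\cap G_0$. The adjoint group of the quotient of $\mathbf G$ by its radical is a product of simple algebraic groups $\mathbf S_i$. The kernels of the surjections $\rho_i:\mathbf G\to\mathbf S_i$ have solvable intersection, and they are permuted under conjugation by $G$. Let $I$ be the set of indices $i$ such that $\rho_i(N_0)\ne1$. For $i\in I$, the closure of $\rho_i(N_0)$ is normal in $\mathbf S_i$, hence equal to $\mathbf S_i$. The group
\[
D=G_0\cap\bigcap_{i\in I}\ker\rho_i
\]
is normal in $G$. The normal subgroup $[D,N_0]\subset D\cap N_0$ is killed by every $\rho_i$. It is therefore solvable, hence finite. As $N_0$ is infinite, $D$ is finite.

For $i\in I$, let $F_i\subset N_0$ be given by Proposition~\ref{prop:simple} for $\rho_i$, and let $F=\bigcup_{i\in I}F_i$. If $P\subset G$ is infinite, then $P'=g^{-1}P\cap G_0$ is infinite for some $g\in G$. Since $D$ is finite, $\rho_i(P')$ is infinite for some $i\in I$. Thus $\mg(F^P)\ge\mg(F_i^{P'})=\infty$.
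\end{proof}

\section{Dispersive sets in Baumslag--Solitar groups}\label{sec:bs}

So far we have only used that tracks are infinite. Their metric properties matter in this section.

Let $G=\BS(k,l)$ with $2\le|k|<|l|$. We use the following standard facts. The group $G$ is torsion-free. Its Bass--Serre tree $\T$ is locally finite and has a vertex $v$ with stabilizer $\langle a\rangle$. The action on the compact space $\partial\T$ is minimal since $|k|,|l|\ge2$, and it is faithful since $|k|\ne|l|$.

\begin{lemma}\label{lem:unb}
For every track $(q_j)$, the sequence $(q_jv)$ is unbounded in $\T$.
\end{lemma}

\begin{proof}
Suppose not. Then $q_j^{-1}v$ takes finitely many values, so the $q_j$ lie in finitely many right cosets of $\langle a\rangle$. Hence $d(q_j,a^{n_j})\le C$ for some constant $C>0$ and some integers $n_j$. Put $\ell_j=d(q_j,q_{j+1})$ and $b_j=a^{n_{j+1}-n_j}$, so that $\|b_j\|\le\ell_j+2C$.

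The stable norm $\lim_{n\to\infty}\|g^n\|/n$ is homogeneous and invariant under conjugation. As $a^k$ is conjugate to $a^l$, we get $\|a^n\|=o(|n|)$.

Fix $D\ge2C$. The elements $b_j$ with $\ell_j\le2D$ belong to a finite subset of $\langle a\rangle$. So there is an integer $J=J(D)\ge8C$ such that every product of at most $J$ of them has norm at most $J/4$. Since the $b_j$ commute, every interval $I=\{i,\dots,i+J-1\}$ satisfies
\[
J\le d(q_i,q_{i+J})\le2C+\frac J4+\sum_{j\in I,\ \ell_j>2D}(\ell_j+2C)\le\frac J2+3\sum_{j\in I}\max\{\ell_j-D,0\}.
\]
Let $\psi_D(\ell)$ be the length of $[0,\ell]\cap[D,D+J(D)]$. It equals either $J$ or $\max\{\ell-D,0\}$. So $\sum_{j\in I}\psi_D(\ell_j)\ge J/6$ for every such interval, and therefore
\[
\liminf_{j\to\infty}\frac1j\sum_{i<j}\psi_D(\ell_i)\ge\frac16.
\]
Now choose $D_1<D_2<\cdots$ so that the intervals $[D_r,D_r+J(D_r)]$ are disjoint. Then $\ell\ge\sum_r\psi_{D_r}(\ell)$, and $\frac1j\sum_{i<j}\ell_i$ tends to infinity. This is impossible for a track.
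\end{proof}

\begin{proposition}\label{prop:bs}
Every nontrivial normal subgroup $N$ of $G$ contains a dispersive set.
\end{proposition}

\begin{proof}
The set of $y\in\partial\T$ with $\card(Ny)\le2$ is closed and $G$-invariant. If it were nonempty, it would be all of $\partial\T$, and every $g\in N$ would satisfy $g^2=e$. So it is empty. By compactness, there is a finite set $F\subset N$ with $\card(Fy)\ge3$ for all $y\in\partial\T$.

Let $P$ be the set of terms of a track, and suppose that $\mg(F^P)<\infty$. Let $\nu$ be the measure on $\partial\T$ given by Lemma~\ref{lem:meas}. By Lemma~\ref{lem:unb}, there are $p_i\in P$ and $\alpha,\beta\in\partial\T$ with $p_iv\to\alpha$ and $p_i^{-1}v\to\beta$. Then $p_i$ converges to $\alpha$ locally uniformly on $\partial\T\setminus\{\beta\}$, and $p_i^{-1}$ converges to $\beta$ locally uniformly on $\partial\T\setminus\{\alpha\}$.

Suppose that $\nu$ has an atom $x$. The set $F^Px$ is finite by Lemma~\ref{lem:meas}.(1). After extraction, $x_f=p_ifp_i^{-1}x$ is independent of $i$ for each $f\in F$, and $p_i^{-1}x$ converges to a point $y$. Choose $f,f'\in F$ such that $fy$, $f'y$ and $\beta$ are distinct. Letting $i$ tend to infinity, we find $x_f=\alpha=x_{f'}$. Hence $fp_i^{-1}x=f'p_i^{-1}x$ for all $i$, and $fy=f'y$, a contradiction.

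Thus $\nu$ has no atom. Choose $f\in F$ with $f\beta\ne\beta$. Then $p_ifp_i^{-1}x\to\alpha$ for every $x\ne\alpha$. This contradicts Lemma~\ref{lem:meas}.(2) with $C=\{\alpha\}$.
\end{proof}

\section{An embedding into a quotient}\label{sec:conv}

We turn to the converse. We use the same quotients as \cite{hly}, and show that excursions away from the orbit all survive in one of them.

\begin{proposition}\label{prop:conv}
Suppose that $G$ has a strongly contracting element $h$. There are $R>0$ and an infinite normal subgroup $N$ such that the projection $G\to G/N$ is injective on $G_R$.
\end{proposition}

\begin{proof}
We are in situation (B) of Section~\ref{sec:class}. Let $C$ be the contraction constant of the axes, and take $R=C$. For every coset $c$ and all $x,x'\in X$,
\begin{equation}\label{eq:lip}
d_c(x,x')\le2|xx'|+2C.
\end{equation}
This is clear if a geodesic $[x,x']$ stays at distance at least $C$ from $Y_c$. Otherwise, it has a point $w$ with $\dist(x,Y_c)\le|xw|+C$ and $\dist(x',Y_c)\le|wx'|+C$, and \eqref{eq:lip} follows from the triangle inequality.

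Let $g\in G_R$, and let $[x,y]$ be a segment as in Definition~\ref{def:scc}. Either $x=y$, or $[x,y]$ is at distance at least $C$ from $Y_c\subset GO$. In both cases $d_c(x,y)\le2C$. By \eqref{eq:lip},
\[
d_c(O,gO)\le d_c(O,x)+d_c(x,y)+d_c(y,gO)\le10C.
\]
Thus, for $g,g'\in G_R$, we have $d_c(gO,g'O)\le20C$ for all $c$. Translating by $g^{-1}$, the element $u=g^{-1}g'$ satisfies
\begin{equation}\label{eq:20}
d_c(O,uO)\le20C\quad\text{for all }c\in G/E.
\end{equation}

Let $L=\max\{L_0,40C+4\xi\}$, and let $N$ be the normal closure of an $L$-large power $h^n$. It suffices to show that no nontrivial $u\in N$ satisfies \eqref{eq:20}. If $u\in\langle h^n\rangle$, then $d_E(O,uO)=\|u\|>L$. Otherwise, Lemmas~\ref{lem:spin} and~\ref{lem:proj}.(1) provide a coset $c$ with $d_c(O,uO)>L/2-2\xi\ge20C$.
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $N$ be an infinite normal subgroup. In case (i), it is $\{f\}$-confined for any $f\in N\setminus K(G)$. So in all three cases it contains a dispersive set, by Propositions~\ref{prop:ah}, \ref{prop:lin} and~\ref{prop:bs}. Proposition~\ref{prop:crit} then gives $\omega(G/N)<\omega(G)$.

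For the last assertion, note that $G$ contains a non-abelian free group. This is classical in cases (i) and (iii). In case (ii), it follows from the Tits alternative, since $G$ is not virtually solvable by Proposition~\ref{prop:lin}. Hence $\omega(G)>0$, and proper cocompact actions are statistically convex-cocompact.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{coro:lin} and~\ref{coro:bs}]
In Corollary~\ref{coro:lin}, infinite normal subgroups are Zariski dense, so no two of them commute and case (ii) applies.

For Corollary~\ref{coro:bs}, we use an observation of \cite{grh}. The endomorphism $\varphi$ of $G=\BS(2,3)$ given by $a\mapsto a^2$ and $t\mapsto t$ is surjective. Its kernel $N$ is nontrivial, hence infinite. For a finite generating set $S$, the growth rate of $G$ with respect to $\varphi(S)$ is that of $G/N$ with respect to the image of $S$. By case (iii), it is smaller than the growth rate of $G$ with respect to $S$.
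\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:iff}]
Since $G$ is acylindrically hyperbolic, the ``if'' part is contained in Theorem~\ref{theo:main}. If the action is not statistically convex-cocompact, then $\omega(G_R)=\omega(G)$ for all $R$. Proposition~\ref{prop:conv} gives an infinite normal subgroup $N$ with $\omega(G/N)\ge\omega(G_R)=\omega(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:conf}]
We claim that every $\Phi$-confined subgroup $H$ contains a dispersive set. For acylindrically hyperbolic groups, this is Proposition~\ref{prop:ah}. In the other case, let $\rho:G\to\mathbf S$ be the map to the adjoint group, whose kernel is $K(G)$. Let $\mathbf H$ be the Zariski closure of $\rho(H)$. The closed sets $\{x\in\mathbf S\mid x\rho(f)x^{-1}\in\mathbf H\}$, for $f\in\Phi$, cover $\rho(G)$ and so cover $\mathbf S$. By irreducibility, one of them equals $\mathbf S$. Thus $\mathbf H$ contains a nontrivial conjugacy class, and $\mathbf H=\mathbf S$. The claim follows from Proposition~\ref{prop:simple}.

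The $\Phi$-confined subgroups form a compact subset of $\{0,1\}^G$ which is invariant under conjugation, and containing a given finite set is an open condition. So there are dispersive sets $F_1,\dots,F_s$ such that every $\Phi$-confined subgroup contains one of them. Proposition~\ref{prop:crit} applies.
\end{proof}

In Theorems~\ref{theo:main} and~\ref{theo:conf}, the estimate \eqref{eq:gap} bounds the gap from below:
\[
\omega(G)-\omega(H\backslash G)\ge\frac{\omega(G)-\sigma}{2}\,\min\Big\{1,\frac1{2M\log Q}\Big\}.
\]
Here $\sigma$ and $Q$ depend only on the action. The subgroup enters only through the integer $M$ of Lemma~\ref{lem:M}, which is obtained by compactness and is not explicit.

\end{document}
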